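\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,textwidth=5.8in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\title{Divergent Birkhoff Normal Forms for the\\ Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Schr\"odinger equation with analytic nonlinearity
$f(|u|^2)u$ on a flat torus has a convergent Birkhoff normal form if and
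only if it is the one-dimensional cubic equation. In every other case all
normal forms diverge, whether or not the normalizing transformation is
required to converge. No genericity or arithmetic condition is imposed.
If $f$ vanishes to order $p$, the term of degree $2n$ has size at least
$(cn/\log^2n)^{n/p}$ on $H^s$ for infinitely many $n$. On rational tori
this identifies the Gevrey order as $1/p$. There we also show that the
remainder $\exp(-c\eps^{-2p})$ given by averaging is optimal up to
logarithms in the exponent. The proof restricts the multiplicities of at
most nine Fourier modes and sums the corresponding coefficients over the
action of the zero mode. Two nearly resonant clusters produce poles of
these sums arbitrarily close to the origin.
\end{abstract}

\section{Introduction}
We determine when the Birkhoff normal form converges for the equation
\[
 i\partial_tu=-\Delta u+f(|u|^2)u
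\]
on a flat torus of dimension $d\ge1$, where $f$ is real analytic and
vanishes to order $p\ge1$ at the origin. Truncations of this formal series
are a basic tool in the study of small solutions over long times
\cite{Bambusi,BambusiGrebert,FaouGrebert}. The full series converges for
the integrable cubic equation on the circle. We show that it converges in
no other case. In particular, it diverges for the cubic equation on the
square torus and for the quintic equation on the circle, with either sign
of the nonlinearity. For these two equations the terms of degree $2n$
grow, at best, like $n^{n+o(n)}$ and $n^{n/2+o(n)}$ along a subsequence.

There are three difficulties. A divergent transformation can produce a
convergent normal form, so nonintegrability does not decide the question.
The linear frequencies are resonant, so the normal form is not unique and
all choices must be excluded. Finally, the equation is fixed: there is no
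parameter to adjust, and on a rational torus the nonzero divisors are
bounded away from zero.

Our proof uses coefficients that are common to all normal forms. We sum
them over the powers of the zero-mode action $r$. An interaction that
transfers $m+1$ quanta to the zero mode then has, to leading order, the
divisor $\delta_*-(m+1)rf'(r)$, with $\delta_*$ of order one. This divisor
vanishes at a point with $|r|\asymp m^{-1/p}$. The main task is to show
that the numerator does not vanish there. We compute its leading
coefficient in a solvable limiting system and return to lattice modes by
polynomial interpolation.

The qualitative conclusion persists when a convolution potential with
Fourier coefficients tending to zero is added. It therefore also covers
nonresonant models, in which the normal form is a uniquely determined
series in the actions.

The closest earlier work is finite-dimensional. Siegel \cite{Siegel}
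proved generic divergence of the normalizing transformation, and Eliasson
asked whether the normal form itself can diverge; see \cite{Krikorian}.
P\'erez-Marco \cite{PerezMarco} showed that, for given nonresonant
frequencies, it either always converges or generically diverges. Gong
\cite{Gong} gave examples with Liouville frequencies. Krikorian
\cite{Krikorian} proved generic divergence, and asked whether a convergent
nondegenerate normal form at a Diophantine equilibrium forces
integrability. Fayad \cite{Fayad} constructed explicit examples. In his
examples with four degrees of freedom, one action shifts a frequency and
so enters the denominators. We use this mechanism too. In \cite{Fayad} the
resonant couplings are inserted into the Hamiltonian, whereas here they
must be shown to arise from a given local nonlinearity.

For Hamiltonian PDEs, convergence is known in integrable situations
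\cite{KuksinPerelman,GrebertKappeler,Maspero,BambusiStolovitch}, recently
including finite Fourier restrictions of the Kirchhoff--Pohozaev equation
\cite{BHMP}. Procesi and Stolovitch \cite{ProcesiStolovitch} developed the
formal theory for momentum-preserving Hamiltonians. When the linear flow
is periodic, averaging leaves an exponentially small remainder
\cite{Bambusi,CCMM}. To our knowledge, neither divergence of the normal
form nor optimality of this remainder was known for any equation of the
above type.

Three further ideas come from the literature. Nonzero interaction
amplitudes on resonances were used as an obstruction to integrability by
Zakharov and Schulman \cite{ZakharovSchulman}. Frequency sets with only
prescribed resonances or near-resonances appear in
\cite{CKSTT,GiulianiGuardia}. Xie \cite{Xie} filters interactions by their
input Fourier layers, so that only selected divisors need to be
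controlled; our filter acts on input multiplicities.

Our contribution is a complete answer to the convergence question for this
family of equations, together with the growth rate on rational tori.

Section~\ref{sec:main} gives the definitions and the main theorem.
Section~\ref{sec:series} constructs the invariant coefficients and
isolates one divisor. Section~\ref{sec:transfer} chooses the modes and
completes the proof. Section~\ref{sec:scope} treats convolution potentials
and lists what remains open. The appendices contain the averaging estimate
and the lattice construction.

\section{Problem and main theorem}\label{sec:main}
\subsection{Hamiltonian and Fourier notation}
Let $\cL\subset\mathbb R^d$ be the frequency lattice of the torus, and put
$\omega_k=|k|^2$. The torus is \emph{rational} if all $\omega_k$ are
integer multiples of one positive number. Let $f$ be real analytic near
zero, with
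\[
 f(r)=f_pr^p+O(r^{p+1}),\qquad f_p\ne0,\quad p\ge1.
\]
A constant term in $f$ can be removed by a phase rotation. Set
$F(r)=\int_0^rf$ and $g(r)=rf'(r)$. With normalized Haar measure, the
Hamiltonian is
\[
 H=H_2+\int F(uv)\,dx,\qquad H_2=\sum_{k\in\cL}\omega_k\xi_k\eta_k,
\]
where $u=\sum\xi_ke^{ik\cdot x}$ and $v=\sum\eta_ke^{-ik\cdot x}$. We treat
$\xi$ and $\eta$ as independent complex variables; physical states satisfy
$\eta=\bar\xi$. The actions are $\xi_k\eta_k$. For $s\ge0$, let
$\|\xi\|_{h^s}^2=\sum(1+|k|^2)^s|\xi_k|^2$, and give $h^s\times h^s$ the
maximum norm.

\subsection{Formal normal forms and their size}
The monomial $\prod\xi_k^{a_k}\eta_k^{b_k}$ has \emph{charge}
$\sum(a_k-b_k)$ and \emph{momentum} $\sum(a_k-b_k)k$. It is
\emph{resonant} if $\sum(a_k-b_k)\omega_k=0$. A formal Hamiltonian is a
formal series of monomials with zero charge and momentum.

A formal map $\mathcal T=(\Phi_k,\Psi_k)_{k\in\cL}$ is \emph{admissible} if
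it is tangent to the identity, preserves $\sum d\xi_k\wedge d\eta_k$, and
commutes with phase rotations and translations. The last condition means
that $\Phi_k$ has charge $1$ and momentum $k$, and that $\Psi_k$ has charge
$-1$ and momentum $-k$. Because of the momentum condition, every
coefficient of a composition or Poisson bracket is a finite sum
\cite{ProcesiStolovitch}. No convergence or reality condition is imposed
on $\mathcal T$.

A \emph{normal form} is a series $Z$ of resonant monomials such that
\[
 H\circ\mathcal T=H_2+Z,\qquad Z=\sum_{n\ge2}Z_{2n},
\]
for some admissible $\mathcal T$, with $Z_{2n}$ homogeneous of degree $2n$.
Birkhoff's algorithm always produces one. We call $Z$ \emph{convergent} if
there are radii $\rho_k>0$ such that its restriction to each finite set of
modes converges absolutely for $|\xi_k|,|\eta_k|<\rho_k$. This requirement
is weak. It holds for the Taylor series of an analytic germ on any Banach
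space of sequences that contains the finitely supported ones.

Let $\|Z_{2n}\|_s\in[0,\infty]$ be the supremum of $|Z_{2n}|$ over the
finitely supported points of the unit ball of $h^s\times h^s$. For a formal
Hamiltonian $G$, let $|G|_\eps$ be the supremum norm of its vector field
$(\partial_\eta G,-\partial_\xi G)$ on the ball of radius $\eps$ in
$h^s\times h^s$. We set $|G|_\eps=\infty$ if this field is not holomorphic
and bounded there. If $G(0)=0$, then $|G|\le2\eps|G|_\eps$ on that ball.
The best remainder at radius $\eps$ is
\[
 \mathcal R(\eps)=\inf\bigl\{|R|_\eps:\ H\circ\mathcal T=H_2+Y+R,\
 Y\text{ resonant},\ |Y|_\eps\le1\bigr\},
\]
where $\mathcal T$ is admissible and $Y,R$ have order at least four.

The upper bounds below come from the classical averaging scheme
\cite{Bambusi}. Appendix~\ref{app:averaging} proves the form we need.

\begin{lemma}[Averaging]\label{lem:averaging}
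Let the torus be rational, and let $Y,R$ be formal Hamiltonians of order at
least four, with $Y$ resonant. There are successive admissible
transformations taking $H_2+Y+R$ to $H_2+Y_N+R_N$, $N\ge1$, where $Y_N$ is
resonant and $R_N$ has order at least $2N+4$. They converge formally, and
the limit $Y_\infty$ agrees with $Y_N$ through degree $2N+2$. There is
$c_0>0$ such that $N(|Y|_\eps+|R|_\eps)\le c_0\eps$ implies
\[
 |R_N|_{\eps/2}\le2^{-N}|R|_\eps,\qquad |Y_N-Y|_{\eps/2}\le2|R|_\eps .
\]
\end{lemma}

\subsection{Main theorem}
Positive constants $c,C$ may depend on $f$, $s$ and the torus.

\begin{theorem}[Divergence and its rate]\label{thm:main}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item A convergent normal form exists if and only if $d=1$ and
$f(r)=f_1r$.
\item In every other case, and for every $s\ge0$, each normal form satisfies
\begin{equation}\label{eq:lower}
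 \|Z_{2n}\|_s\ge\Bigl(\frac{cn}{\log^2n}\Bigr)^{n/p}
 \quad\text{for infinitely many }n.
\end{equation}
If the torus is rational and $s>d/2$, some normal form satisfies
$\|Z_{2n}\|_s\le(Cn)^{n/p}$ for all $n$.
\item Let the torus be rational, let $s>d/2$, and exclude the
one-dimensional cubic equation. Then, for all small $\eps$,
\[
 \exp\bigl(-C\eps^{-2p}|\log\eps|^3\bigr)\le\mathcal R(\eps)
 \le\exp\bigl(-c\eps^{-2p}\bigr).
\]
\end{enumerate}
\end{theorem}

Under the hypotheses of (iii), the smallest possible value of
$\limsup_n\log\|Z_{2n}\|_s/(n\log n)$ is therefore exactly $1/p$. The
convergence statement in (i) and the two upper bounds are known. The
divergence and the lower bounds are new.

\section{Filtered action series}\label{sec:series}
\subsection{A three-wave divisor}
We begin with a formal calculation that explains the construction; the
proofs do not rely on it. Linearize the equation at a constant plane wave
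of mass $r$. Relative to that wave, mode $k$ has frequency
\[
 \sqrt{\omega_k^2+2g(r)\omega_k}=\omega_k+g(r)+O(g(r)^2/\omega_k).
\]
For large modes, the interaction $k_1,k_2\to k_1+k_2$ thus has divisor
close to $\delta_*-g(r)$, where $\delta_*=2k_1\cdot k_2$. For the cubic
equation, removing it contributes approximately
\[
 -\frac{4f_1^2r}{\delta_*-f_1r}
\]
to the coefficient of the product of the actions of $k_1$ and $k_2$. If
$\delta_*$ takes arbitrarily small nonzero values, these poles approach
$r=0$. On a rational torus it does not, and interactions of unbounded order
are needed. Proposition~\ref{prop:pole} gives an exact formula at every
order.

\subsection{The truncated equations}
Fix $b\ge2$ and a vector $\sigma^*\in\Z^b$ with no zero entry. Put
$m_i=|\sigma_i^*|$ and $D=m_1+\dots+m_b$. Let $e_1,\dots,e_b$ be the unit
vectors of $\Z^b$, let $e_0=0$, and define
\[
 \cB=\{\sigma\in\Z^b:|\sigma_i|\le m_i\},\qquad
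 \cB'=\cB\setminus\{e_0,\dots,e_b\}.
\]
For $\sigma\in\Z^b$ write $\sigma_0=1-\sigma_1-\dots-\sigma_b$. Given modes
$k_0=0,k_1,\dots,k_b$, the associated divisors are
\begin{equation}\label{eq:divisors}
 \delta(\sigma)=\omega_{\sigma_1k_1+\dots+\sigma_bk_b}
 -\sum_{i=0}^b\sigma_i\omega_{k_i}.
\end{equation}
They vanish at $e_0,\dots,e_b$. In this subsection we keep $\delta(e_i)=0$
and regard $\delta(\sigma)$, $\sigma\in\cB'$, as independent nonzero complex
parameters, with reciprocals $x_\sigma$.

Write $\xi_i,\eta_i$ for the variables of mode $k_i$, and $I_i=\xi_i\eta_i$.
The filter is the passage to the algebra
\[
 \cA=\C[[\xi_0,\eta_0,\dots,\xi_b,\eta_b]]\big/
 (\xi_i^{m_i+1},\eta_i^{m_i+1}:1\le i\le b).
\]
The zero mode is not truncated. The derivations
$\cN_i=\xi_i\partial_{\xi_i}-\eta_i\partial_{\eta_i}$, $0\le i\le b$, act on
$\cA$. The \emph{type} of a monomial is its vector of eigenvalues under
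$\cN_1,\dots,\cN_b$; it belongs to $\cB$. Let $\Pi_\sigma$ project onto type
$\sigma$, let $\av{\cdot}$ project onto products of actions, and let $u^*$
be obtained from $u$ by exchanging $\xi$ and $\eta$. Put
$\delta=\sum\delta(\sigma)\Pi_\sigma$ and
$\tilde\delta=\sum\delta(-\sigma)\Pi_\sigma$.

We seek
\[
 u=\sum_{i=0}^b\xi_i\gamma_i+w,\qquad v=\sum_{i=0}^b\eta_i\gamma_i+\tilde w
\]
and $\mu=(\mu_0,\dots,\mu_b)$. Here $w$ and $\tilde w^*$ have charge one and
types in $\cB'$, hence order at least three. The $\gamma_i$ and $\mu_i$ are
series in the actions, with constant terms $1$ and $0$ respectively. The
equations are
\begin{equation}\label{eq:system}
 \begin{gathered}
 (\delta-\mu\cdot\cN)u+f(uv)u=0,\qquad
 (\tilde\delta+\mu\cdot\cN)v+f(uv)v=0,\\
 \av{v\,\cN_iu}=I_i\quad(0\le i\le b).
 \end{gathered}
\end{equation}
For $i\ge1$, the element $I_i^{m_i}$ annihilates $\xi_i$, $\eta_i$ and the
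range of $\cN_i$. We therefore take $\gamma_i$ and $\mu_i$ of degree less
than $m_i$ in $I_i$. Define
\[
 E=\av{v\,\delta u+F(uv)},
\]
and let $\Gamma(r)=\sum_j\Gamma_jr^j$ be the coefficient of
$I_1^{m_1}\cdots I_b^{m_b}$ in $E$, with $I_0=r$.

\begin{lemma}[Truncated solution]\label{lem:solution}
System \eqref{eq:system} has a unique solution. It satisfies $v=u^*$, and
its coefficients are polynomials in the $x_\sigma$. There is
$\rho\in(0,1)$, depending only on $f$ and $b$, with the following property.
If $|x_\sigma|\le1/(D+1)$ for all $\sigma\in\cB'$, then
\[
 \|u\|,\ \|\mu_i\|,\ \|E\|\le1,
\]
where $\|\cdot\|$ sums the moduli of the coefficients with weight
$\rho^{\mathrm{degree}}$.
\end{lemma}
\begin{proof}
The action constraints and the first equation are equivalent to
\begin{equation}\label{eq:fixed}
 \begin{gathered}
 \gamma_i^2=1-I_i^{-1}\av{\tilde w\,\cN_iw},\qquad
 \mu_i\gamma_i=\xi_i^{-1}\Pi_{e_i}\bigl(f(uv)u\bigr),\\
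 w=\sum_{\sigma\in\cB'}x_\sigma\Pi_\sigma\bigl(\mu\cdot\cN w-f(uv)u\bigr).
 \end{gathered}
\end{equation}
The first line is read modulo $I_i^{m_i}$ when $i\ge1$. Each monomial being
divided contains the factor by which it is divided. The second equation of
\eqref{eq:system} gives a formula for $\tilde w$ like that for $w$.

Thus $(w,\tilde w)$ determines $\gamma$, then $\mu$, then a new pair
$(w,\tilde w)$. A change of order $n$ in the old pair changes $\gamma$ and
$\mu$ at order at least $n+1$, and the new pair at order at least $n+2$.
This proves uniqueness. Iteration from zero preserves $\tilde w=w^*$ and
converges formally, with coefficients polynomial in $x$. For the limit, the
second equation of \eqref{eq:system} is the image of the first under $*$.

For the bounds, consider the ball $\|w\|\le\rho^2/(D+1)$, with
$\tilde w=w^*$. On elements of charge one, each $\cN_i$ has norm at most
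$D+1$. Division by $\xi_i$ or $I_i$ costs $\rho^{-1}$ or $\rho^{-2}$. Hence,
with constants depending only on $f$ and $b$,
\[
 \|\gamma_i-1\|\le C\rho^2,\quad \|u\|\le C\rho,\quad
 \|f(uv)u\|\le C\rho^3,\quad \|\mu_i\|\le C\rho^2.
\]
As functions of $w$, these four quantities have Lipschitz constants $C$,
$C$, $C\rho^2$ and $C\rho$. The new $w$ therefore has norm at most
$C\rho^3/(D+1)$ and Lipschitz constant $C\rho^2$. For small $\rho$, the map
is a contraction of the ball. Finally, $\delta u=\mu\cdot\cN u-f(uv)u$ has
norm at most $C\rho^3$, so $\|E\|\le C\rho^4$.
\end{proof}

We also choose $\rho$ so that $|g(r)|\le1$ for $|r|\le\rho^2$. The
polynomial dependence allows some $x_\sigma$ to vanish. By
\eqref{eq:fixed}, $u$ then has no component of those types, and the first
equation of \eqref{eq:system} holds for all other types.

\subsection{Independence of the normal form}
\begin{lemma}[Invariant coefficients]\label{lem:invariance}
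Suppose that $k_1,\dots,k_b\in\cL$ and that the divisors
\eqref{eq:divisors} are nonzero on $\cB'$. Then, in every normal form, the
coefficient of $I_0^jI_1^{m_1}\cdots I_b^{m_b}$ equals $\Gamma_j$.
Consequently, for $n=j+D$,
\begin{equation}\label{eq:cauchy}
 |\Gamma_j|\le(b+1)^n\prod_{i=1}^b(1+|k_i|^2)^{sm_i}\,\|Z_{2n}\|_s .
\end{equation}
\end{lemma}
\begin{proof}
The modes are distinct, because $k_i=k_l$ with $0\le i<l$ would give
$\delta(e_i-e_l)=0$. Let $\hat H=H\circ\mathcal T=H_2+Z$. Since
$\mathcal T$ is symplectic, it conjugates the two vector fields:
\begin{equation}\label{eq:conjugacy}
 \sum_{l\in\cL}\bigl(\partial_{\eta_l}\hat H\,\partial_{\xi_l}
 -\partial_{\xi_l}\hat H\,\partial_{\eta_l}\bigr)\Phi_k
 =(\partial_{\eta_k}H)\circ\mathcal T,
\end{equation}
and similarly for $\Psi_k$. Set the variables of all modes other than
$k_0,\dots,k_b$ equal to zero. After this restriction, let
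$u=\sum_k\Phi_k$, $v=\sum_k\Psi_k$ and $\mathsf Z(I)=\av{\hat H}$. The sums
are well defined because a monomial determines its momentum.

A monomial of $\partial_{\eta_l}\hat H$ has charge one and momentum $l$.
Since $\hat H$ is resonant, its type satisfies $\delta(\sigma)=0$. If it is
nonzero in $\cA$, then $\sigma=e_i$ and $l=k_i$ for some $i$, and it is
$\xi_i$ times a product of actions. The same reasoning applies to
$\partial_{\xi_l}\hat H$. In $\cA$, the left side of \eqref{eq:conjugacy}
therefore equals $\sum_i(\partial_{I_i}\mathsf Z)\cN_i\Phi_k$.

Summation over $k$ turns convolutions into products. Also,
$\sum_k\omega_k\Phi_k=(\delta+\sum_i\omega_{k_i}\cN_i)u$. We obtain the
first two equations of \eqref{eq:system} with
$\mu_i=\partial_{I_i}\mathsf Z-\omega_{k_i}$.

Before truncation, the restricted form
$\sum_k\Psi_k\,d\Phi_k-\sum_i\eta_i\,d\xi_i$ is closed. It involves finitely
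many variables, so it equals $dG$ for a formal series $G$. Contract with
$\cN_i$ and use $\av{\cN_iG}=0$. Products of actions have zero momentum, so
the result is $\av{v\,\cN_iu}=I_i$.

Write $\Pi_{e_i}u=\xi_i\gamma_i$ and $\Pi_{-e_i}v=\eta_i\tilde\gamma_i$, and
put $\vartheta_i=(\tilde\gamma_i/\gamma_i)^{1/2}$. The substitution
$(\xi_i,\eta_i)\mapsto(\vartheta_i\xi_i,\vartheta_i^{-1}\eta_i)$ fixes the
actions, preserves the equations, and makes $\gamma_i=\tilde\gamma_i$. After
it, $(u,v,\mu)$ is the solution of Lemma~\ref{lem:solution}. Hence, in $\cA$,
\[
 \mathsf Z=\av{H\circ\mathcal T}
 =\sum_i\omega_{k_i}\av{v\,\cN_iu}+E=\sum_i\omega_{k_i}I_i+E.
\]
This proves the first assertion. Cauchy's inequality on the polydisc with
radii $(b+1)^{-1/2}(1+|k_i|^2)^{-s/2}$ gives \eqref{eq:cauchy}.
\end{proof}

\subsection{Dependence on one divisor}
Put $\delta_*=\delta(\sigma^*)$ and $x_*=1/\delta_*$. For $i\ge1$, let
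$y_i=\xi_i$ if $\sigma_i^*>0$, and $y_i=\eta_i$ otherwise. The
\emph{one-sided restriction} sets the variable conjugate to each $y_i$ equal
to zero and puts $\xi_0=\eta_0=z$. We write $r=z^2$ and $g=g(r)$. Under this
restriction, $u$ and $v$ become polynomials in $y$ whose monomials divide
$y^{\mathbf m}=\prod y_i^{m_i}$.

\begin{proposition}[Exact pole formula]\label{prop:pole}
There are series $A(z)$, $B(r)$ and $\Gamma^\flat(r)$, independent of
$\delta_*$, such that
\begin{equation}\label{eq:pole}
 \Gamma(r)=\Gamma^\flat(r)-\frac{A(z)^2}{\delta_*+B(r)}.
\end{equation}
Suppose that
\begin{equation}\label{eq:large}
 |x_\sigma|\le\frac1{8D}\qquad(\sigma\in\cB'\setminus\{\sigma^*\}).
\end{equation}
Then they are holomorphic in these $x_\sigma$ and in $|z|<\rho$, with
\begin{equation}\label{eq:bounds}
 |A|\le(D+1)\rho^{-D},\qquad
 \sum_j|\Gamma^\flat_j|\rho^{2j}\le\rho^{-2D},\qquad
 |B-\sigma_0^*g|\le|g|^2 .
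\end{equation}
\end{proposition}
\begin{proof}
\emph{The coefficient of type $\sigma^*$.}
At $y=0$ the one-sided solution has $u=v=z$ and $\mu_0=f(r)$. Let
$\nu_i(r)$, $i\ge1$, be the restriction of $\mu_i-\mu_0$. Take a nonconstant
monomial in $y$ of type $\sigma$. By \eqref{eq:system}, its coefficients
$U,\tilde U$ in $u,v$ satisfy
\begin{equation}\label{eq:block}
 \begin{pmatrix}\delta(\sigma)-\nu\cdot\sigma+g&g\\
 g&\delta(-\sigma)+\nu\cdot\sigma+g\end{pmatrix}
 \begin{pmatrix}U\\ \tilde U\end{pmatrix}
 =-\begin{pmatrix}S_\sigma\\ \tilde S_\sigma\end{pmatrix}.
\end{equation}
The sources depend only on the coefficients of proper divisors of the
monomial, and they vanish in degree one. For the monomial $\xi_i$, this
system and the action constraint give
\begin{equation}\label{eq:nu}
 \nu_i=g-\frac{g^2}{\delta(-e_i)+\nu_i+g},\qquad U^2-\tilde U^2=1.
\end{equation}
The monomial $\eta_i$ is symmetric. Thus $\nu_i$ and the coefficients of
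degree one depend only on $\delta(-e_i)$. In higher degrees the matrix is
invertible at $z=0$. By induction, the coefficients of all proper divisors
of $y^{\mathbf m}$ are independent of $\delta_*$. Eliminating $\tilde U$ at
$\sigma=\sigma^*$, we find that the coefficient of $y^{\mathbf m}$ in $u$ is
\[
 U_*=-\frac{A}{\delta_*+B},
\]
where, with $d_*=\delta(-\sigma^*)+\nu\cdot\sigma^*+g$,
\begin{equation}\label{eq:AB}
 A=S_{\sigma^*}-\frac{g\tilde S_{\sigma^*}}{d_*},\qquad
 B=g-\nu\cdot\sigma^*-\frac{g^2}{d_*}.
\end{equation}

\emph{The derivative of the energy.}
We use a Hellmann--Feynman identity in the full algebra $\cA$. Let a prime
denote $\partial/\partial\delta_*$. Equations \eqref{eq:system} and
$\av{\cN_i(u'v)}=0$ give
\[
 \begin{aligned}
 E'&=\av{v\,\Pi_{\sigma^*}u}+\av{v'\,\mu\cdot\cN u}-\av{u'\,\mu\cdot\cN v}\\
 &=\av{v\,\Pi_{\sigma^*}u}+\sum_i\mu_i\av{v\,\cN_iu}'
 =\av{v\,\Pi_{\sigma^*}u}.
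 \end{aligned}
\]
A monomial of type $\sigma^*$ in $\cA$ is $y^{\mathbf m}$ times a monomial in
$\xi_0,\eta_0$. Since $v=u^*$, it follows that
$\Gamma'=U_*^2=A^2/(\delta_*+B)^2$. We integrate each Taylor coefficient from
$\delta_*=\infty$. This gives \eqref{eq:pole}, with $\Gamma^\flat$ the value
of $\Gamma$ at $x_*=0$.

\emph{Bounds.}
Lemma~\ref{lem:solution} gives the bound for $\Gamma^\flat$. It also gives
$|U_*|\le\rho^{-D}$ when $|x_*|\le1/(D+1)$. Since $A=-\partial_{x_*}U_*$ at
$x_*=0$, Cauchy's inequality bounds $A$. Finally, $|\nu_i|\le2$, so $d_*$ and
the denominator in \eqref{eq:nu} have modulus at least $4D$. Hence
$|B-\sigma_0^*g|\le(D+1)|g|^2/(4D)$. Holomorphy follows from locally uniform
convergence of the series.
\end{proof}

\section{Transfer to lattice modes}\label{sec:transfer}
Apart from the one-dimensional cubic equation, every equation falls under at
least one of the following cases.
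\begin{enumerate}[label=(\alph*),leftmargin=2.4em]
\item The function $f$ is not linear.
\item We have $f=f_1r$, and $\cL$ contains two independent vectors whose Gram
matrix is a real multiple of an integer matrix.
\item We have $f=f_1r$, and $\cL$ contains two independent vectors whose Gram
matrix is not such a multiple.
\end{enumerate}
Case (c) does not occur on rational tori; it is treated in
Section~\ref{subsec:proof}. Until then we assume (a) or (b).

\subsection{Two nearly resonant clusters}
In case (a), set $q=5$ and $\chi=(1,1,1,-1,-1)$. In case (b), set $q=3$ and
$\chi=(1,1,-1)$. A \emph{cluster} is a tuple $(l_1,\dots,l_q)$ with
$\sum\chi_al_a=0$, and its \emph{detuning} is $\sum\chi_a|l_a|^2$.

We use two clusters, $(k_1,\dots,k_q)$ and $(k_{q+1},\dots,k_{2q})$, and
apply Section~\ref{sec:series} to the first $b=2q-1$ modes. Extend $\chi$ by
zeros to $\Z^b$. For a large integer $m$, put
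\[
 \sigma^\sharp=(0,\dots,0,\chi_1,\dots,\chi_{q-1}),\qquad
 \sigma^*=m\chi+\sigma^\sharp .
\]
Then $D=qm+q-1$ and $\sigma_0^*=-(m+1)$. Define
\[
 \Sigma=\{e_0,e_1,\dots,e_b,\sigma^\sharp\}+\Z\chi .
\]
The next lemma is proved in Appendix~\ref{app:clusters}.

\begin{lemma}[Lattice clusters]\label{lem:clusters}
There are $\lambda,C_0>0$ with the following property. Let $m\ge2$, and let
$\Lambda,\Lambda'\in\lambda\Z\setminus\{0\}$ have modulus at most $m^3$. Then
there are two clusters with detunings $\Lambda,\Lambda'$ whose entries are
nonconstant polynomials in a parameter $L$. For positive integers $L$, the
entries lie in $\cL$ and have length at most $(mL)^{C_0}$. Moreover,
\begin{equation}\label{eq:onSigma}
 \delta(e_a+j\chi)=-j\Lambda\quad(0\le a\le b),\qquad
 \delta(\sigma^\sharp+j\chi)=-j\Lambda-\Lambda'.
\end{equation}
For $\sigma\in\cB\setminus\Sigma$, the divisor $\delta(\sigma)$ is a
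nonconstant polynomial in $L$, of modulus at least $8D$ for complex
$|L|\ge m^{C_0}$.
\end{lemma}

We take $\Lambda\ge8D$ and $\Lambda'=-m\Lambda-\delta_*$, with
$\delta_*\in[\lambda,2\lambda]$. Then
$\delta(\sigma^\sharp+j\chi)=(m-j)\Lambda+\delta_*$, so \eqref{eq:large} holds
on $\Sigma$.

Whenever \eqref{eq:large} holds, \eqref{eq:bounds} gives
\begin{equation}\label{eq:scaled}
 \delta_*+B(m^{-1/p}\varrho)=\delta_*-pf_p\varrho^p+o(1)\qquad(m\to\infty).
\end{equation}
This is locally uniform in $\varrho$ and uniform in the parameters. Fix a
root of the polynomial on the right. By Rouch\'e's theorem, for large $m$
there is a unique corresponding zero $r_*$ of $\delta_*+B$. It is simple,
depends holomorphically on the $x_\sigma$, and satisfies
$|r_*|\asymp m^{-1/p}$.

\subsection{The limiting amplitude}
Consider the limit $L=\infty$: the divisors on $\Sigma$ are given by
\eqref{eq:onSigma}, and $x_\sigma=0$ off $\Sigma$. Here $\Lambda\ge8D$ may be
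any real number. Neither $-e_i$, $i\ge1$, nor $-\sigma^*$ belongs to
$\Sigma$. Hence \eqref{eq:nu} and \eqref{eq:AB} give
\[
 \nu_i=g,\qquad A=S_{\sigma^*},\qquad B=-(m+1)g,
\]
and each $y_i$ occurs with coefficient one in exactly one of $u,v$. The zero
$r_*$ solves $(m+1)g(r_*)=\delta_*$ and does not depend on $\Lambda$. In this
subsection we evaluate at $r=z^2=r_*$ and put $\Theta=\Lambda+g$.

\begin{proposition}[Limiting amplitude]\label{prop:amplitude}
Let $\ell=2m$ in case \textup{(a)}, and $\ell=3m-1$ in case \textup{(b)}. For
large $m$, the quantity $\Theta^\ell A$ is a polynomial in $\Theta$ of degree
at most $\ell$. Its constant term has modulus at least $m^{-Cm}$.
\end{proposition}
\begin{proof}
We use the one-sided solution with $x_*=0$. In it, $u$ has types in $\Sigma$
and $v$ has types in $-\Sigma$. Write $F_{ij}=\partial_u^i\partial_v^jF(uv)$,
and let $\kappa$ be the value of $F_{q_+q_-}$ at $u=v=z$, where
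$q_\pm=(q\pm1)/2$.

In case (b), $\kappa=2f_1z$. In case (a), the term $r^j$ of $F$ contributes
$j^2(j-1)^2(j-2)z^{2j-5}$, and $F$ has a term with $j\ge3$. In both cases
$\kappa$ is a nonzero analytic function of $z$, so $|\kappa|\ge m^{-C}$.

\smallskip\noindent\emph{Equations for the first cluster.}
First set $y_{q+1}=\dots=y_b=0$. Write $u=\sum_{a=0}^qu_a$ and
$v=\sum_{a=0}^qv_a$, where $u_a$ has types in $e_a+\Z\chi$ and $v_a$ has
types in $-e_a+\Z\chi$. Assign types $e_a$ and $-e_a$ to the symbols $u_a$
and $v_a$. For a power series in these symbols, let $[\,\cdot\,]$ keep the
monomials with type in $\Z\chi$. Put
\[
 \tau=y_1\cdots y_q,\qquad \cD=\Theta\cN_1,\qquad\text{so that }\cD\tau=\Theta\tau .
\]
On a term of $u$ of type $e_a+j\chi$, the operator $\delta-\mu\cdot\cN$ equals
$-j\Theta-f(r)-g\mathbf 1_{a\ge1}$, while $\cN_1=j+\mathbf 1_{a=1}$. The
equations are therefore
\begin{equation}\label{eq:model}
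 \cD u_a=\partial_{v_a}h,\qquad \cD v_a=-\partial_{u_a}h,
\end{equation}
where
\[
 h=\Theta u_1v_1-f(r)\sum_{a=0}^qu_av_a-g\sum_{a=1}^qu_av_a+[F(uv)].
\]
Each coefficient of degree at least two is obtained from lower ones by
inverting $\pm j\Theta$, or a matrix of determinant $-j^2\Theta^2$, with
$j\ge1$. We may thus solve \eqref{eq:model} in $\C[[y_1,\dots,y_q]]$ without
truncation. The truncated solution is the image of this one.

For $a\ge1$, let $(\varphi_a,\psi_a)$ be $(u_a,v_a)$ if $\chi_a=1$, and
$(v_a,u_a)$ otherwise. Then $\varphi_a=y_a(1+O(\tau))$ and
$\psi_a\in(\tau/y_a)\C[[\tau]]$. Define three series in $\tau$ by
\[
 J=u_1v_1,\qquad X=\frac{v_0}z\prod_a\varphi_a=\tau+O(\tau^2),\qquad
 X'=\frac{u_0}z\prod_a\psi_a .
\]
A monomial of charge zero and type in $\Z\chi$ is a product of factors
$u_av_a$ and of a power of $X$ or $X'$, up to a constant. It follows from
\eqref{eq:model} that $\cD$ annihilates $\chi_au_av_a-J$ for $a\ge1$, as well
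as $\sum_{a\ge0}u_av_a$ and $h$. These series in $\tau$ are therefore
constant. Since $\sum\chi_a=1$,
\begin{equation}\label{eq:product}
 u_av_a=\chi_aJ\ \ (a\ge1),\qquad u_0v_0=r-J,\qquad
 XX'=\Bigl(\prod_a\chi_a\Bigr)\Bigl(1-\frac Jr\Bigr)J^q .
\end{equation}

The functions $F_{11}$ and $F_{22}$ depend only on $uv$, and $F_{11}=f+g$.
Put $S_1=\sum_{a\ge1}u_av_a$ and $S_2=\sum_{a\ge1}(u_av_a)^2$. The part of
$[F(uv)]$ that contains neither $X$ nor $X'$ begins with
\[
 F(u_0v_0)+F_{11}(u_0v_0)S_1+\tfrac14F_{22}(u_0v_0)(2S_1^2-S_2).
\]
Here $S_1=J$ and $S_2=qJ^2$. Define, at the point $r$,
\[
 \beta=f'-2F_{11}'+F_{22},\qquad \alpha=\tfrac12\beta-\tfrac q4F_{22}.
\]
Conservation of $h$ and the equation for $u_1v_1$ now read
\begin{equation}\label{eq:reduced}
 \Theta J+\alpha J^2+\kappa(X+X')=\mathcal O,\qquad
 \cD J=-\kappa(X-X')+\mathcal O.
\end{equation}
Each $\mathcal O$ is a series in $(J,X,X')$, independent of $\Theta$, in the
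ideal generated by $J^3$, $JX$, $JX'$, $X^2$ and $X'^2$.

\smallskip\noindent\emph{The second cluster.}
Evaluate $Q=[F_{11}]-f(r)-g$ and $K=[F_{q_+q_-}]$ on the solution just found.
These are series in $\tau$, and $Q(0)=0$. Let $P$ solve $\cD P=QP$ with
$P(0)=1$.

Restore $y_{q+1},\dots,y_b$, and let $y^\sharp$ be their product. By the
definition of $\Sigma$, the only new terms in $u$ and $v$ are series in $\tau$
multiplied by a single $y_{q+a}$, and one term $y^\sharp W(\tau)$ in $u$. If
$\chi_a=1$, the term with $y_{q+a}$ lies in $u$ and equals $y_{q+a}P$. If
$\chi_a=-1$, it lies in $v$ and equals $y_{q+a}P^{-1}$. The product of these
$q-1$ terms is $y^\sharp P^2$.

Because $\delta_*=(m+1)g$, the operator $\delta-\mu\cdot\cN$ equals
$(m-j)\Theta-f(r)-g$ on type $\sigma^\sharp+j\chi$. The equations for $j<m$,
together with the definition of the source at $j=m$, give
\[
 (m\Theta-\cD+Q)W+KP^2=A\tau^m+O(\tau^{m+1}).
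\]
After division by $P$, the first term becomes $(m\Theta-\cD)(W/P)$, which has
no $\tau^m$ term. Hence
\begin{equation}\label{eq:coefficient}
 A\text{ is the coefficient of }\tau^m\text{ in }KP .
\end{equation}
Put $\hat P=Pv_0/z$. To first order in $J$ we have $Q=(F_{22}-F_{11}')J$ and
$v_0^{-1}\partial_{u_0}h=(F_{11}'-f')J$. Also, $K$ has charge $-1$. Therefore
\begin{equation}\label{eq:phase}
 KP=\kappa\hat P\bigl(1+O(J,X,X')\bigr),\qquad
 \cD\log\hat P=\beta J+O(J^2,X,X').
\end{equation}
The error series are again independent of $\Theta$.

\smallskip\noindent\emph{Rescaling.}
Replace $(\tau,J,X,X')$ by
\[
 (\Theta^2\tau,\Theta J,\Theta^2X,\Theta^3X')\ \text{ if }q=5,\qquad
 (\Theta^3\tau,\Theta^2J,\Theta^3X,\Theta^3X')\ \text{ if }q=3,
\]
and let a dot denote $\tau\partial_\tau$. After common powers of $\Theta$ are
cancelled, \eqref{eq:reduced}, \eqref{eq:phase} and the last identity in
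\eqref{eq:product} contain only nonnegative powers of $\Theta$.

The first coefficients are $X_1=1$ and $J_1=-\kappa$. Since $q\ge3$, the
identity for $XX'$ expresses the $i$th coefficient of $X'$ through lower
coefficients of $J$ and $X$. For $i\ge2$, the two equations \eqref{eq:reduced}
then determine $J_i+\kappa X_i$ and $iJ_i+\kappa X_i$ from lower coefficients.
By induction, all rescaled coefficients, including those of $KP$, are
polynomials in $\Theta$.

\smallskip\noindent\emph{Case \textup{(a)}.}
At $\Theta=0$ the equations reduce to
\[
 \dot J=-\kappa X=J+\alpha J^2,\qquad (\log\hat P)^{\textstyle\cdot}=\beta J,
 \qquad KP=\kappa\hat P .
\]
As $r\to0$,
\[
 \beta\sim pf_pr^{p-1}(p^2-p-1),\qquad
 \alpha\sim-\tfrac14pf_pr^{p-1}(3p^2+7p+2).
\]
In particular, $|\alpha|\ge m^{-C}$. The solution is
\[
 J=-\frac{\kappa\tau}{1+\alpha\kappa\tau},\qquad
 \hat P=(1+\alpha\kappa\tau)^{-\beta/\alpha}.
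\]
By \eqref{eq:coefficient}, $\Theta^{2m}A$ is a polynomial with constant term
\[
 \kappa\binom{-\beta/\alpha}{m}(\alpha\kappa)^m .
\]
As $m\to\infty$, the exponent $-\beta/\alpha$ tends to
$4(p^2-p-1)/(3p^2+7p+2)\in(-1,2)$. This limit is not an integer, because
neither $p^2-p-1$ nor $p^2-11p-6$ has an integer root. The binomial
coefficient thus has modulus at least $c^m/m!$, which gives the lower bound.

\smallskip\noindent\emph{Case \textup{(b)}.}
At $\Theta=0$ we have $J=-\kappa(X+X')$, $\dot J=-\kappa(X-X')$ and
$XX'=-J^3$. Hence
\[
 \dot J^2=J^2+4\kappa^2J^3,\qquad J=-\frac{\kappa\tau}{(1+\kappa^3\tau)^2}.
\]
The rescaled form of \eqref{eq:phase} is
$(\log\hat P)^{\textstyle\cdot}=\Theta\beta J+O(\Theta^2)$ and
$KP=\kappa\hat P+O(\Theta^2)$. Therefore
\[
 KP=\kappa-\Theta\frac{\beta\kappa^2\tau}{1+\kappa^3\tau}+O(\Theta^2).
\]
So $\Theta^{3m-1}A$ is a polynomial with constant term
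$(-1)^m\beta\kappa^{3m-1}$. Here $\beta=-f_1\ne0$, and the lower bound
follows.

In both cases \eqref{eq:bounds} shows that $A$ stays bounded as
$\Lambda\to\infty$. The degree is therefore at most $\ell$.
\end{proof}

\subsection{Interpolation and coefficient bounds}
\begin{proposition}[Transfer at a fixed multiplicity]\label{prop:transfer}
Assume \textup{(a)} or \textup{(b)}. No normal form is convergent. Moreover,
for every sufficiently large $m$ and every normal form, there is an index $n$
such that
\begin{equation}\label{eq:key}
 m\le n\le Cm\log^2m,\qquad \|Z_{2n}\|_s\ge(cm)^{n/p}.
\end{equation}
The constants and the threshold for $m$ do not depend on the normal form.
\end{proposition}
\begin{proof}
Take $\delta_*=\lambda$.

\smallskip\noindent\emph{Choice of $\Lambda$.}
Let $\Lambda$ run over the first $\ell+1$ multiples of $\lambda$ that are at
least $8D$. The corresponding values of $\Theta$ are $\lambda$-separated and
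have modulus at most $Cm$. Apply Lagrange interpolation to the polynomial of
Proposition~\ref{prop:amplitude}, and evaluate at $\Theta=0$. The weights are
at most $(Cm)^\ell$. Hence $|A|\ge m^{-Cm}$ at $L=\infty$ for one of these
values. Fix this $\Lambda$, and take the clusters of Lemma~\ref{lem:clusters}
with $\Lambda'=-m\Lambda-\lambda$.

\smallskip\noindent\emph{Choice of $L$.}
Put $t=1/L$ and $t_0=m^{-C_0}$. For $|t|\le t_0$, the $x_\sigma$ are
holomorphic in $t$ and satisfy \eqref{eq:large}. By \eqref{eq:pole}, $A^2$ is
a function of $r$. Let $\phi(t)$ be its value at $r_*(t)$. Then $\phi$ is
holomorphic, with
\[
 |\phi(t)|\le C^m,\qquad |\phi(0)|\ge m^{-Cm}.
\]
Let $L_1,\dots,L_{N_1}$ be the first $N_1=\lceil C_1m\log m\rceil$ integers
that are at least $4/t_0$. Hermite's remainder formula on the circle $|t|=t_0$
gives
\[
 \Bigl|\phi(0)-\sum_i\phi(1/L_i)\prod_{j\ne i}\frac{L_i}{L_i-L_j}\Bigr|
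 \le3^{-N_1}C^m .
\]
For large $C_1$, the right side is at most $|\phi(0)|/2$. The products are at
most $m^{CN_1}$ in modulus. Some integer $L\le m^C$ therefore satisfies
\begin{equation}\label{eq:residue}
 |\phi(1/L)|\ge\exp(-Cm\log^2m).
\end{equation}
Fix this $L$. The modes now lie in $\cL$, have length at most $m^C$, and
satisfy the hypothesis of Lemma~\ref{lem:invariance}.

\smallskip\noindent\emph{Divergence.}
We have $(\delta_*+B)(\Gamma-\Gamma^\flat)=-A^2$. At $r_*$ the first factor
vanishes and the right side does not. The radius of convergence of $\Gamma$ is
thus at most $|r_*|\le Cm^{-1/p}$. If a normal form were convergent,
Lemma~\ref{lem:invariance} would make this radius at least $\rho_0^2$ for
every $m$, which is impossible.

\smallskip\noindent\emph{Size of the coefficients.}
Let $T_N$ be the Taylor polynomial of degree $N$ of $\Gamma-\Gamma^\flat$. The
function $A^2+(\delta_*+B)T_N$ vanishes to order greater than $N$ at $r=0$ and
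equals $\phi(1/L)$ at $r_*$. By \eqref{eq:scaled}, $|\delta_*+B|\le C$ on the
disc $|r|\le2|r_*|$. Schwarz's lemma on that disc and \eqref{eq:bounds} give
\[
 |\phi(1/L)|\le2^{-N}\Bigl(C^m+C\sum_{j\le N}|\Gamma_j|\,|2r_*|^j\Bigr).
\]
Choose $N=\lceil C_2m\log^2m\rceil$ with $C_2$ large. By \eqref{eq:residue},
some $j\le N$ satisfies
\[
 |\Gamma_j|\ge2^{N/2}|2r_*|^{-j}\ge2^{N/2}(cm)^{j/p}.
\]
For $n=j+D$, inequality \eqref{eq:cauchy} yields
\[
 \|Z_{2n}\|_s\ge(b+1)^{-n}m^{-CD}2^{N/2}(cm)^{j/p}.
\]
Since $b\le9$ and $D\asymp m$, this implies \eqref{eq:key} for large $m$.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The integrable equation.}
For $f(r)=2r$ on $\mathbb R/\Z$, we use \cite[Theorem~1.1]{Maspero}; see also
\cite{GrebertKappeler}. It provides an analytic symplectic change of variables
near zero in $h^1\times h^1$, tangent to the identity. In the new variables,
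mass and momentum keep their form and $H$ is an analytic function of the
actions. A symplectic map preserving mass and momentum commutes with their
flows, so this map is admissible and its normal form is convergent. Other
periods and other values of $f_1$, of either sign, reduce to this case by a
complex dilation of $(\xi,\eta)$ and multiplication of $H$ by a constant.

\smallskip\noindent\emph{Cases \textup{(a)} and \textup{(b)}.}
Proposition~\ref{prop:transfer} gives divergence. In \eqref{eq:key} we have
$m\ge cn/\log^2n$, and $n\to\infty$ with $m$. This proves \eqref{eq:lower}.

\smallskip\noindent\emph{Case \textup{(c)}.}
Let $\mathbf k,\mathbf k'$ be the two given vectors. For at least one
$k_1\in\{\mathbf k,\mathbf k',\mathbf k+\mathbf k'\}$, the numbers
$k_1\cdot\mathbf k$ and $k_1\cdot\mathbf k'$ are rationally independent.
Indeed, one of the first two choices works if $\mathbf k\cdot\mathbf k'\ne0$,
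and the third works otherwise. Replace $k_1$ by a multiple with $|k_1|\ge3$.
By Dirichlet's theorem, there are arbitrarily large $k_2\in\cL$ with
$0<|k_1\cdot k_2|\le C/|k_2|$.

Apply Section~\ref{sec:series} with $b=D=2$ and $\sigma^*=(1,1)$, so that
$\delta_*=2k_1\cdot k_2$. The other divisors on $\cB'$ are
\[
 2|k_i|^2,\qquad 2|k_i|^2-\delta_*,\qquad 2|k_1|^2+2|k_2|^2+\delta_*
 \qquad(i=1,2).
\]
Thus \eqref{eq:large} holds for large $k_2$. The cubic term of
\eqref{eq:fixed} and the bounds \eqref{eq:bounds} give, uniformly in $k_2$,
\[
 A^2=4f_1^2r+O(r^2),\qquad B=-f_1r+O(r^2).
\]
So $\Gamma$ has a pole at $r=(1+o(1))\delta_*/f_1$. These poles tend to zero,
and Lemma~\ref{lem:invariance} excludes convergence.

For fixed $j\ge1$, formula \eqref{eq:pole} shows that $\Gamma_j$ is a
polynomial of degree $j$ in $1/\delta_*$. Its leading coefficient is
$-4f_1^{j+1}$, and its other coefficients are bounded uniformly in $k_2$.
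Hence $|\Gamma_j|\ge c_j|k_2|^j$ for large $k_2$. By \eqref{eq:cauchy},
$\|Z_{2j+4}\|_s=\infty$ for every $j>2s$. This completes (i) and
\eqref{eq:lower}.

\smallskip\noindent\emph{Upper bounds.}
Let the torus be rational and $s>d/2$. Since $H^s$ is an algebra,
$|H-H_2|_\eps\le C\eps^{2p+1}$ for small $\eps$. Lemma~\ref{lem:averaging}
applies with $Y=0$ whenever $N\eps^{2p}\le c$. Take $N=n$ and
$\eps^{2p}=c/n$. Cauchy's inequality for $Y_N$ shows that $Z=Y_\infty$
satisfies $\|Z_{2n}\|_s\le(Cn)^{n/p}$. Applying the lemma at radius $2\eps$
with $N\asymp\eps^{-2p}$ gives the upper bound in (iii).

\smallskip\noindent\emph{Lower bound for the remainder.}
Let $H\circ\mathcal T=H_2+Y+R$ be as in the definition of $\mathcal R(\eps)$.
We may assume $|R|_\eps\le1$. With the constants of \eqref{eq:key}, choose the
smallest integer $m$ such that $(cm)^{1/p}\ge2\eps^{-2}$, and put
\[
 N=\lceil Cm\log^2m\rceil,\qquad \eps'=\eps^2/N .
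\]
The vector fields of $Y$ and $R$ vanish to third order, so
$|Y|_{\eps'}+|R|_{\eps'}\le2(\eps'/\eps)^3$. For small $\eps$,
Lemma~\ref{lem:averaging} therefore applies at radius $\eps'$. The resulting
series $Z=Y_\infty$ is a normal form of $H$. Cauchy's inequality for $Y$ and
for $Y_N-Y$ gives
\[
 \|Z_{2n}\|_s\le\eps^{-2n}+|R|_\eps(\eps'/2)^{-2n}\qquad(n\le N).
\]
For the index in \eqref{eq:key}, the left side is at least $2^n\eps^{-2n}$.
Hence
\[
 |R|_\eps\ge(\eps'/2)^{2N}\ge\exp\bigl(-C\eps^{-2p}|\log\eps|^3\bigr).\qedhere
\]
\end{proof}

\section{Scope of the result}\label{sec:scope}
\subsection{Convolution potentials}
A convolution potential is often added to remove the linear resonances
\cite{BambusiGrebert,FaouGrebert}. This does not restore convergence.

\begin{proposition}
Let $\omega_k=|k|^2+V_k$, where $V_k\in\mathbb R$ and $V_k\to0$ as
$|k|\to\infty$. If $d\ge2$ or $f$ is not linear, no normal form is convergent.
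\end{proposition}
\begin{proof}
The lemmas and the proposition of Section~\ref{sec:series} hold for arbitrary
real frequencies. In cases (a) and (b), take the modes of
Lemma~\ref{lem:clusters} and let $L\to\infty$ through the integers. The
divisors off $\Sigma$ still tend to infinity. Since $k_1,\dots,k_{2q}$ tend to
infinity, the divisors on $\Sigma$ converge to \eqref{eq:onSigma} with
$\Lambda,\Lambda'$ replaced by $\Lambda-V_0,\Lambda'-V_0$.

For large $m$, fix $m\Lambda+\Lambda'\in\lambda\Z$ so that the limiting value
of $\delta_*$ lies in $[\lambda,2\lambda]$. By
Proposition~\ref{prop:amplitude}, the limiting amplitude is nonzero for one of
the first $\ell+1$ values $\Lambda\in\lambda\Z$ with $\Lambda-V_0>8D$. By
continuity, for large $L$ the function $\delta_*+B$ has a zero of size
$O(m^{-1/p})$ at which $A\ne0$. Divergence follows as before.

In case (c), take $|k_1|$ large in terms of $\sup|V_k|$. The values
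$k_1\cdot k_2$ are dense in $\mathbb R$, even when $|k_2|$ is required to be
large. Hence
\[
 \delta_*=2k_1\cdot k_2+V_{k_1+k_2}-V_{k_1}-V_{k_2}+V_0
\]
takes arbitrarily small nonzero values while \eqref{eq:large} holds. The poles
found in Section~\ref{subsec:proof} again tend to zero.
\end{proof}

\subsection{Limits of the argument}
We do not know whether the logarithms in Theorem~\ref{thm:main} can be
removed. The modes depend on $m$, so we do not prove divergence on one fixed
finite set of modes. The theorem concerns transformations that respect phase
rotations and translations, as those of the usual algorithms do. Part (iii)
bounds the accuracy of such normalizations; it does not construct solutions
that drift on the corresponding time scale. Finally, the one-dimensional cubic
equation with a nonzero convolution potential is not covered, because the
five-wave coefficient $\kappa$ vanishes for it.

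\appendix
\section{The averaging estimate}\label{app:averaging}
\begin{proof}[Proof of Lemma~\ref{lem:averaging}]
The flow $\varphi^t$ of $H_2$ is an isometry of $h^s\times h^s$ with some
period $T$. Let $\bar R$ be the average of $R\circ\varphi^t$ over a period,
which is the resonant part of $R$. Put $G=\bar R-R$. With the appropriate
sign, $W=\pm T^{-1}\int_0^Tt\,G\circ\varphi^t\,dt$ solves $\{H_2,W\}=G$. At
every radius $\varrho$,
\[
 |\bar R|_\varrho\le|R|_\varrho,\qquad |W|_\varrho\le T|R|_\varrho .
\]
Let $\psi^t$ be the flow of $W$. The admissible map $\psi^1$ takes $H_2+Y+R$
to $H_2+Y_++R_+$, where $Y_+=Y+\bar R$ and
\[
 R_+=(Y+R)\circ\psi^1-(Y+R)+\int_0^1(G\circ\psi^t-G)\,dt .
\]
The order of $R_+$ exceeds that of $R$ by at least two. Iterating this step
proves the formal assertions.

Let $\theta=\eps/(2N)$ and suppose $|W|_\varrho\le\theta/8$. Cauchy's estimate
for the commutator of two vector fields, integrated along the flow, gives
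\[
 |K\circ\psi^t-K|_{\varrho-\theta}\le C\theta^{-1}|W|_\varrho|K|_\varrho
 \qquad(0\le t\le1)
\]
for every Hamiltonian $K$. Therefore
\[
 |R_+|_{\varrho-\theta}\le
 CN\eps^{-1}\bigl(|Y|_\varrho+|R|_\varrho\bigr)|R|_\varrho .
\]
As long as the remainders are halved at each step, the norms of $Y_j$ and
$R_j$ have sum at most $|Y|_\eps+2|R|_\eps$. For small $c_0$, the halving then
continues for $N$ steps, each of which reduces the radius by $\theta$. Summing
the increments $\bar R_j$ bounds $Y_N-Y$.
\end{proof}

\section{Construction of the clusters}\label{app:clusters}
\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
\emph{Clusters from matrices.}
We associate a cluster linearly with each $2\times2$ matrix $M$. In case (a),
fix a nonzero $\mathbf k\in\cL$ and take
\[
 \bigl(M_{11},\ M_{22}+M_{12},\ M_{22}-M_{21},\
 M_{22}+M_{12}-M_{21},\ M_{11}+M_{22}\bigr)\,\mathbf k .
\]
Its detuning is $-2|\mathbf k|^2\det M$. In case (b), let the two given vectors
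have Gram matrix $\lambda_0G$, with $G$ integral and $\lambda_0>0$. In
coordinates with respect to these vectors, take
\[
 l_1=\binom{M_{11}}{M_{21}},\qquad
 l_2=\operatorname{adj}(G)\binom{M_{22}}{-M_{12}},\qquad l_3=l_1+l_2 .
\]
The detuning is $-2l_1\cdot l_2=-2\lambda_0\det G\,\det M$. In both cases it
equals $-\lambda\det M$ for a fixed $\lambda>0$. Integer matrices give lattice
clusters. Real matrices give, among others, all real clusters on a fixed line
through the origin.

For the first cluster use
\[
 M=\begin{pmatrix}1&t_1\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\t_2&1\end{pmatrix}
 \begin{pmatrix}1&t_3\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\0&-\Lambda/\lambda\end{pmatrix}.
\]
For real parameters, this covers all matrices with determinant
$-\Lambda/\lambda$ and $M_{21}\ne0$. Define $M'$ for the second cluster in the
same way from $t_4,t_5,t_6$ and $\Lambda'$.

Each $\delta(\sigma)$ is a quadratic form in $(M,M')$, so it has degree at most
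two in each $t_i$. Substitute $t_i=L^{3^{i-1}}$. Distinct monomials become
distinct powers of $L$, so nonconstant polynomials remain nonconstant. The same
holds for the modes, which are nonzero linear functions of $M$ or $M'$.

For $\sigma\in\cB$, the polynomial $\delta(\sigma)$ has bounded degree. Its
coefficients have modulus at most $m^C$ and lie in $|\mathbf k|^2\Z$ or
$\lambda_0\Z$. If it is nonconstant, its modulus is therefore at least $c|L|$
for $|L|\ge m^{C'}$. This gives the stated bounds for large $C_0$. Formula
\eqref{eq:onSigma} follows from the cluster relations. It remains to show that
a constant divisor has $\sigma\in\Sigma$.

\smallskip\noindent\emph{Constant divisors.}
Suppose $\delta(\sigma)$ is constant. By density, the quadratic form is
constant on the product of the two level sets of the determinant. Replacing $M$
by $-M$ shows that its mixed part vanishes there, and hence everywhere, since
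these level sets span. Each of the other two parts is then constant on its
level set. By homogeneity, it is a multiple of the determinant.

Extend $\sigma$ by $\sigma_{2q}=0$, and let $\chi,\chi'\in\Z^{2q}$ be the sign
vectors of the two clusters. We have shown that there are real $j,j'$ such that
$\mathbf c=\sigma-j\chi-j'\chi'$ satisfies
\begin{equation}\label{eq:square}
 \Bigl(\sum_a\mathbf c_al_a\Bigr)^2=\sum_a\mathbf c_al_a^2
\end{equation}
for all pairs of real scalar clusters $(l_1,\dots,l_{2q})$.

The right side has no term that mixes the clusters. The linear form on the left
must therefore vanish on one of them. On that cluster, $\mathbf c$ is a
multiple of the sign vector. The multiple is zero by \eqref{eq:square}, since
the detuning is not identically zero. Number the entries of the other cluster
$1,\dots,q$.

If $q=3$, substitute $l_3=l_1+l_2$ and compare coefficients. Both
$\mathbf c_1+\mathbf c_3$ and $\mathbf c_2+\mathbf c_3$ lie in $\{0,1\}$, and
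their product is $\mathbf c_3$. So $\mathbf c$ is zero or a unit vector.

If $q=5$, put $\theta_a=\chi_a\mathbf c_a$. Consider the clusters with only two
nonzero entries, $l_a=\chi_a$ and $l_{a'}=-\chi_{a'}$. Identity
\eqref{eq:square} and its polarization give
\[
 (\theta_a-\theta_{a'})^2=\mathbf c_a+\mathbf c_{a'},\qquad
 (\theta_{a_1}-\theta_{a_2})(\theta_{a_3}-\theta_{a_4})=0
\]
for distinct indices. The second identity forces four of the $\theta_a$ to be
equal. For these four indices, the first identity shows that the $\mathbf c_a$
have pairwise sums zero, so they vanish. The remaining entry satisfies
$\mathbf c_a^2=\mathbf c_a$. Again $\mathbf c$ is zero or a unit vector.

It follows that $j$ and $j'$ are integers. The condition $\sigma_{2q}=0$ gives
$j'=\mathbf c_{2q}$. If $\mathbf c_{2q}=0$, then $\sigma=e_a+j\chi$ for some
$0\le a\le b$. Otherwise $\sigma=\sigma^\sharp+j\chi$. In both cases
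$\sigma\in\Sigma$.
\end{proof}

\end{document}
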